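\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\def\bC{\mathbb C}\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}
\def\bi{\mathbf i}\def\bs{\backslash}
\def\fg{\mathfrak g}\def\fh{\mathfrak h}\def\fn{\mathfrak n}\def\fz{\mathfrak z}
\def\cK{\mathcal K}\def\cL{\mathcal L}\def\cS{\mathcal S}
\def\cV{\mathcal V}\def\cX{\mathcal X}
\def\s{\sigma}\def\olS{\overline S}\def\olPhi{\overline\Phi}\def\olp{\overline\wp}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\orb}{orb}\DeclareMathOperator{\df}{def}
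\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Period maps with discrete monodromy]
{Projective completion of period maps with discrete monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a polarized variation of real Hodge structures, over a base of any dimension, whose monodromy is discrete, neat, and unipotent at infinity. We prove that its period map extends to a Hausdorff logarithmic manifold of nilpotent orbits, and that the image of the extension is a projective variety. No integral or rational structure is assumed.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}

Let $S$ be a smooth quasi-projective variety carrying a polarized variation of \emph{real} Hodge structures. Write $(V,Q)$ for a fibre, $G=\Aut(V,Q)$, $\fg$ for the Lie algebra of $G$, and $D\subset\check D$ for the period domain and its compact dual. Fix a \emph{discrete} subgroup $\Gamma\le G$ containing the monodromy, so that there is a period map
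\[
  \Phi:S\ \to\ \Gamma\bs D\,.
\]
We assume that $\Gamma$ is neat and that the local monodromy at infinity is unipotent. If the monodromy group is discrete and the local monodromy is quasi-unipotent, this can be arranged on a finite \'etale cover \cite[6.11]{Rag}.

When $\Gamma$ preserves a lattice in $V$ and $\dim S=2$, Deng and Robles \cite{DR} extend $\Phi$ to a logarithmic manifold of nilpotent orbits, and the image is a compact algebraic space. We remove both hypotheses and make the image projective. Let $\Lambda=\bigotimes_p\det F^p$ be the Griffiths line bundle.

\begin{theorem}\label{T:main}
There are a smooth projective completion $\olS\supset S$ with simple normal crossing boundary, and a Hausdorff logarithmic manifold $X$ whose points are $\Gamma$--conjugacy classes of nilpotent orbits, with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The quotient $\Gamma\bs D$ is open and dense in $X$, and $\Phi$ extends to a morphism $\olPhi:\olS\to X$ of logarithmic manifolds.
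\item The image $\olp=\olPhi(\olS)$ is a projective variety. More precisely, $\Lambda$ extends to $\olp$, and there is an effective Cartier divisor $E$ with support $\olp\setminus(\Gamma\bs D)$ such that $m\Lambda-E$ is ample for all $m\gg0$.
\end{enumerate}
\end{theorem}

\noindent The theorem follows from Theorems \ref{T:space}, \ref{T:extend} and \ref{T:proj} below. All three depend on a finiteness property of arbitrary discrete groups (Theorem \ref{T:finite}), which takes the place of reduction theory.

In particular the closure of $\Phi(S)$ in $\Gamma\bs D$ is quasi-projective. Moreover, write $\olPhi^*E=\sum a_i[S_i]$, with $S_i$ the boundary divisors. Then $m\Lambda-\sum a_i[S_i]$ is semi-ample on $\olS$ and defines the Stein factorization of $\olPhi$. Up to this factorization, that is the description asked for in \cite[\S1.1]{DR}.

\begin{remark}[Examples]
Discrete monodromy without an invariant lattice occurs for non-arithmetic ball quotients \cite{DM}. It also occurs in the infinite family of hypergeometric subgroups of $\mathrm{Sp}_4(\bR)$ studied by Filip and Fougeron \cite{FF}.
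\end{remark}

\begin{remark}[Scope]
Unipotence at infinity is necessary, since it holds for every map that extends to the charts of \S\ref{S:space}. We do not claim that $X$ is the full space $\Gamma\bs D_\Sigma$ of a weak fan: for a given cone, $X$ may contain only an open set of its nilpotent orbits. Variations of mixed Hodge structure are not treated.
\end{remark}

\subsection{Completions of period maps}

For $D$ hermitian and $\Gamma$ arithmetic, Theorem \ref{T:main} comes from the theory of projective toroidal compactifications \cite{AMRT}. Mok \cite{Mok} proved projectivity for the compactifications of non-arithmetic ball quotients.

For general $D$ the known completions concern integral variations. Kato--Usui \cite{KU} and Kato--Nakayama--Usui \cite{KNU} attach a logarithmic manifold to a weak fan, and Usui \cite{Us} proved that extended period maps have algebraic image. Deng--Robles \cite{DR} construct the weak fan when $\dim S=2$. In any dimension, Deng--Tsimerman \cite{DT} complete the Stein factorization of $\Phi$ to a compact algebraic space, without an ambient logarithmic manifold. Liu--Shen \cite{LS} recently proved that this completion can be chosen projective. The open image is quasi-projective by Bakker--Brunebarbe--Tsimerman \cite{BBT}. Without a lattice, the same authors prove quasi-projectivity of the open image up to Stein factorization \cite{BBT2}.

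\subsection{Nilpotent orbits}

A \emph{nilpotent cone} is a cone $\s=\sum\bR_{\ge0}N_i$ spanned by finitely many commuting nilpotent elements of $\fg$. We write $\s^\circ$ for its relative interior and $\s_\bR$, $\s_\bC$ for its spans. A flag $F\in\check D$ induces a filtration $F^\bullet\fg$ of $\fg_\bC$.

\begin{definition}
A \emph{nilpotent orbit} is a pair $(\s,Z)$, with $Z=\exp(\s_\bC)F$, such that $\s\subset F^{-1}\fg$ and $\exp(\bi\sum y_iN_i)F\in D$ when all $y_i\gg0$. A point $F\in Z$ is \emph{positive} if $\exp(\bi N)F\in D$ for every $N\in\s$. Two nilpotent orbits $(\s,Z)$ and $(\s',Z')$ are \emph{linked} if $\s^\circ\cap\s'^\circ\ne\emptyset$ and $Z\cap Z'\neq\emptyset$.
\end{definition}

Positive points always exist, and $\s$ contains no line. The set
\[
  \cL\ =\ \{N\in\fg \hbox{ nilpotent}\ |\ \exp N\in\Gamma\}
\]
is closed and discrete in $\fg$. We call $\s$ \emph{rational} if it is spanned by elements of $\cL$. Then $\cL_\s=\cL\cap\s_\bR$ is a lattice in $\s_\bR$, and we put $\Gamma_\s=\exp\cL_\s$.

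\subsection{Relationship to the Baily--Borel compactification}\label{S:BB}

The proof of projectivity in \cite{LS} works over the Baily--Borel compactification of Bakker--Filipazzi--Mauri--Tsimerman \cite{BFMT}. It builds $E$ from Lefschetz determinants, computed in integral bases. Neither tool is available here. For example, let $V_1$, $V_2$ be the standard real variations on a Hilbert modular surface, and take $V=V_1\oplus V_2\oplus V_2$. Sections of $\Lambda^m$ are modular forms of weight $(m,2m)$. These vanish at the cusps, so $\Lambda$ is not semi-ample. The Lefschetz determinant at a cusp is $y_1y_2^2$, which is not invariant under the units.

We replace the determinants by covolumes of unipotent subgroups of $\Gamma$, and the Baily--Borel compactification by a Noetherian induction. Two steps are adapted from \cite{LS}: the use of a concave envelope whose slopes are identified by maximization (end of \S\ref{S:height}), and the decomposition \eqref{E:c1}. The link between extension data and normal bundles behind the latter is due to Green--Griffiths--Robles \cite{GGR}.

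\subsection{The Kato--Nakayama--Usui construction for discrete groups}

Call a nilpotent orbit \emph{simple} if its cone is rational and it is linked to no $\Gamma$--translate other than itself. Let $\cX$ be the set of $\Gamma$--conjugacy classes of simple nilpotent orbits. Two points of $\cX$ are \emph{linked} if they have linked representatives.

\begin{theorem}\label{T:space}
The set $\cX$ is a logarithmic manifold, not necessarily Hausdorff, containing $\Gamma\bs D$ as a dense open subset. Two points that are not linked have disjoint neighborhoods.
\end{theorem}

\noindent For a $\Gamma$--stable weak fan $\Sigma$ of rational cones, $\Gamma\bs D_\Sigma$ is therefore a Hausdorff open subset of $\cX$. This extends the construction of \cite{KU,KNU}, in the pure case, to all neat discrete groups.

\begin{theorem}\label{T:extend}
For a suitable $\olS$ the period map extends to a morphism $\olPhi:\olS\to\cX$. Its image lies in a Hausdorff open subset $X\supset\Gamma\bs D$, and is a compact algebraic space.
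\end{theorem}

\begin{theorem}\label{T:proj}
The extension in Theorem \ref{T:extend} can be chosen so that Theorem \ref{T:main}\emph{(ii)} holds.
\end{theorem}

\subsection*{Organization of the paper}
Section \ref{S:finite} states the finiteness theorem and prepares the asymptotic estimates. Sections \ref{S:space}, \ref{S:subdiv} and \ref{S:proj} prove Theorems \ref{T:space}, \ref{T:extend} and \ref{T:proj}. The finiteness theorem is proved in Section \ref{S:proof}, independently of these three sections. The standard facts (A1)--(A5) are stated in Section \ref{S:app}.

\section{A finiteness property}\label{S:finite}

Fix a norm $|\cdot|$ on $\fg_\bC$ and a Riemannian metric on $\check D$. The Hodge norm at $p\in D$ is $|\cdot|_p$. We write $a_n=O(t_n^{-\infty})$ if $t_n^ea_n\to0$ for every $e\ge0$.

Let $\s$ be a nilpotent cone with nonzero generators $N_1,\dots,N_k$. Put $N(y)=\sum y_iN_i$ and $\df_i(F')=\dist(N_i,F'^{-1}\fg)$.

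\begin{definition}
A sequence $(y_n,F_n)\in\bR^k_{\ge0}\times\check D$ is \emph{tame} if $F_n$ converges to a positive point $F$ of a nilpotent orbit for $\s$, and $\df_i(F_n)=O(y_{n,i}^{-\infty})$ for each $i$. We set $p_n=\exp(\bi N(y_n))F_n$.
\end{definition}

\noindent If all $y_{n,i}\to\infty$, positivity of $F$ can be arranged by moving a constant from $y_n$ to $F_n$. Decreasing the coordinates of $y_n$ preserves tameness.

\begin{theorem}\label{T:finite}
Let $(y_n,F_n)$ and $(y'_n,F'_n)$ be tame sequences for two cones with generators $N_i,N_i'\in\cL$. Suppose that $p_n=\gamma_np_n'$ with $\gamma_n\in\Gamma$. Then, along a subsequence, $\gamma_n=\gamma$ is constant, and there are $a_n,a_n'\ge0$ such that $y_n-a_n$ and $y_n'-a_n'$ are bounded and
\[
  N(a_n)\ =\ \Ad_\gamma N'(a_n')\,.
\]
\end{theorem}

\noindent The proof is in \S\ref{S:proof}. The rest of this section does not involve $\Gamma$.

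\subsection{Normalization of tame sequences}

As in \cite{CDK}, we take the limiting direction of $y_n$, subtract the component of $y_n$ in that direction, and repeat. After passing to a subsequence this gives
\[
  y_n\ =\ t_1\theta_1+\cdots+t_d\theta_d+b_n\,,\qquad t_a/t_{a+1}\to\infty\,,\quad t_{d+1}=1\,,
\]
with $b_n$ convergent. The $t_a$ depend on $n$, and the $\theta_a$ are fixed and linearly independent. If $y_n$ stays within bounded distance of a linear subspace, the $\theta_a$ lie in that subspace.

Add a large multiple of $\theta_{a-1}$ to $\theta_a$, successively, and of $\theta_d$ to $b_n$. We may then assume that $\theta_a,b_n\ge0$ and that the supports $I_a$ of the $\theta_a$ increase with $a$. Absorb $\exp(\bi N(b_n))$ into $F_n$, and put $A_a=N(\theta_a)$. The resulting \emph{normal form} is
\[
  p_n\ =\ \exp\big(\bi\textstyle\sum_at_aA_a\big)F_n\,,\qquad
  \df_i(F_n)=O(t_a^{-\infty})\ \hbox{ for } i\in I_a\,.
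\]
Let $W^a,Y_a,e_a,o_a$ be the data attached to $(A_1,\dots,A_d;F)$ in (A3).

\begin{lemma}\label{L:orbit}
Let $F$ lie in a nilpotent orbit for $\s$. Near $F$ the set $H_\s=\{F'\,|\,\s\subset F'^{-1}\fg\}$ is a submanifold on which the centralizer of $\s$ in $\fg_\bC$ is infinitesimally transitive. Moreover $\dist(F',H_\s)=O(\sum\df_i(F'))$.
\end{lemma}

\begin{proof}
The set $H_\s$ is the zero set of the section $(N_i \bmod F'^{-1}\fg)_i$. The kernel of its derivative at $F$ is the image in $\fg_\bC/F^0\fg$ of $\{\zeta\,|\,[\zeta,N_i]\in F^{-1}\fg\ \forall i\}$. The map $\zeta\mapsto([\zeta,N_i])_i$ is a morphism of mixed Hodge structures of type $(-1,-1)$. By strictness, the kernel is the image of the centralizer. So the section vanishes on the orbit of the centralizer and is an immersion transversally to it.
\end{proof}

\begin{lemma}\label{L:approx}
For a tame sequence in normal form, $e_1p_n\to o_1$. In particular, every tame sequence has $p_n\in D$ for large $n$.
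\end{lemma}

\begin{proof}
Let $H_a$ and $\fz_a$ be the submanifold and the centralizer of Lemma \ref{L:orbit} for $\{N_i\}_{i\in I_a}$, with $I_0=\emptyset$. Let $F_n^a$ be a point of $H_a$ nearest to $F_n$, and put $F_n^{d+1}=F$. Both $F_n^{a-1}$ and $F_n^a$ lie in $H_{a-1}$, at distance $O(t_a^{-\infty})$. Hence $F_n^{a-1}=\exp(\zeta_a)F_n^a$ with $\zeta_a\in\fz_{a-1}$ of size $O(t_a^{-\infty})$. Therefore
\[
  p_n=\exp(\zeta_1')\cdots\exp(\zeta'_{d+1})\exp\big(\bi\textstyle\sum_at_aA_a\big)F\,,
\]
where $\zeta'_a=\Ad\big(\exp\bi\sum_{b\ge a}t_bA_b\big)\zeta_a\in\fz_{a-1}$ is still $O(t_a^{-\infty})$. For $b<a$ we have $\fz_{a-1}\subset\ker\ad A_b\subset W_0^b$. So $\Ad(e_1)$ enlarges $\zeta_a'$ by at most a power of $t_a$, and $\Ad(e_1)\zeta_a'\to0$. Now apply (A3).
\end{proof}

\subsection{The polarizing cone}

Suppose that $\s$ admits a nilpotent orbit, and let $\hat F$ be an $\bR$--split flag as in (A2). Let $C(\s)$ be the connected component of $\{N\in\s_\bR\,|\,W(N)=W(\s)\}$ containing $\s^\circ$.

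\begin{lemma}\label{L:cone}
The set $C(\s)$ is a connected component of $\{N\in\s_\bR\,|\,\exp(\bi N)\hat F\in D\}$. It is an open convex cone whose closure contains no line.
\end{lemma}

\begin{proof}
Let $\Omega$ be the component containing $\s^\circ$. It is a cone, because the grading of $\hat F$ rescales $\s_\bR$. Fix $N\in\Omega$ and consider the set of $M\in\Omega$ with $M+\bR_{\ge0}N\subset\Omega$. It contains $N$, is open by Lemma \ref{L:approx}, and is closed by (A1) and the completeness of $D$. So it is all of $\Omega$, and $\Omega$ is convex. By (A1) its closure contains no line, and by (A2) we have $\Omega\subset C(\s)$.

Conversely, the Hodge--Riemann forms of $N\in C(\s)$ are nondegenerate and vary continuously. So every such $N$ polarizes $(W(\s),\hat F)$, and $C(\s)\subset\Omega$.
\end{proof}

\section{The space of nilpotent orbits}\label{S:space}

\subsection{Local models}

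The local models are those of \cite[Chapter 3]{KU}. Let $(\s,Z)$ be a nilpotent orbit with nonzero generators $N_i\in\cL$. Let $T_\s$ be the affine toric variety of $\s$, with torus $\s_\bC/\cL_\s$, and let $\mathbf e:\s_\bC\to T_\s$ be the natural map. Each point of $T_\s$ has the form $q=\mathbf e(a)0_\tau$. Here $\tau$ is a face of $\s$, and $0_\tau=\lim_{s\to\infty}\mathbf e(\bi sM)$ for $M\in\tau^\circ$. Put
\[
  \tilde E_\s=\{(q,F')\in T_\s\times\check D\ |\ \tau\subset F'^{-1}\fg\}\,,\quad
  \orb(q,F')=(\tau,\exp(\tau_\bC+a)F')\,.
\]
The pair $\orb(q,F')$ is defined modulo $\Gamma_\s$.

We give $\tilde E_\s$ the \emph{strong topology}. This is the finest topology for which every holomorphic map from an analytic space to $T_\s\times\check D$ with values in $\tilde E_\s$ is continuous. The structure sheaf and log structure are pulled back from $T_\s\times\check D$. Restricting a frame of the annihilator of $F'^{-1}\fg$ to $\s_\bC$ gives logarithmic one-forms, and $\tilde E_\s$ is the set of log points where these vanish. So for any submanifold $\cS\subset\check D$, the open subsets of $\tilde E_\s\cap(T_\s\times\cS)$ are logarithmic manifolds \cite[\S3.5]{KU}.

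Choose nonzero generators $m$ of the monoid dual to $\s\cap\cL$, and put $r_i(q)=\max\{|q^m| : m(N_i)>0\}$. Then $r_i(q)=0$ exactly when $N_i\in\tau$. For $F\in Z$ define $B_n\subset\tilde E_\s$ by the inequalities
\[
  \dist(F',F)<1/n\,,\qquad r_i(q)<e^{-n}\,,\qquad \df_i(F')\,|\log r_i(q)|^n<1\,.
\]
The last expression is read as $0$ where $r_i=0$. On an analytic space mapping to $\tilde E_\s$, the Nullstellensatz gives $\df_i=O(r_i^\epsilon)$ locally. So the $B_n$ are decreasing open neighborhoods of $(0_\s,F)$.

\begin{proposition}\label{P:links}
Let $B_n$ and $B_n'$ be attached to $(\s,Z)$ and $(\s',Z')$. The following hold for large $n$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item For every $u\in B_n$, the pair $\orb(u)$ is a nilpotent orbit.
\item Consider the $\gamma\in\Gamma$ for which $\orb(u)$ is linked to $\gamma\orb(u')$ for some $u\in B_n$ and $u'\in B_n'$. They form finitely many double cosets $\Gamma_\s\gamma\Gamma_{\s'}$. For each such $\gamma$, the orbits $(\s,Z)$ and $\gamma(\s',Z')$ are linked.
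\end{enumerate}
\end{proposition}

\begin{proof}
First take points $(\mathbf e(c_n),F_n)\in B_n$ over the torus. Translating by $\cL_\s$ and passing to a subsequence, write $c_n=x_n+\bi N(b+y_n)$. Here $x_n\in\s_\bR$ converges, $y_n\ge0$, and $b\ge0$ is fixed with $\exp(\bi N(b))F$ positive. Since $y_{n,i}\le|\log r_i|$, the sequence $(y_n,\exp(x_n+\bi N(b))F_n)$ is tame.

If $u\in B_n$ has face $\tau$, the flags of $\orb(u)$ that are deep enough along $\tau$ have the form $\exp(c)F'$ with $(\mathbf e(c),F')\in B_n$. So a failure of (i) for all $n$ would contradict Lemma \ref{L:approx}.

If (ii) fails for all $n$, choose $\gamma_n$ occurring for $(B_n,B_n')$. We can arrange that either they lie in distinct double cosets, or none of them links $(\s,Z)$ and $(\s',Z')$. Move a common flag far along a common interior vector. This gives $\exp(c_n)F_n=\gamma_n\exp(c_n')F_n'$ as above, after changing $\gamma_n$ within its double coset.

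By Theorem \ref{T:finite}, $\gamma_n=\gamma$ along a subsequence. The vector $M_n=N(a_n)=\Ad_\gamma N'(a_n')$ is at bounded distance from both $\im c_n$ and $\Ad_\gamma\im c_n'$. So it lies in $\s^\circ\cap\Ad_\gamma\s'^\circ$ for large $n$. A limit point of $\exp(c_n-\bi M_n)F_n$ lies in $Z\cap\gamma Z'$. Both alternatives are contradicted.
\end{proof}

\subsection{Proof of Theorem \ref{T:space}}

Let $(\s,Z)$ be simple. By Proposition \ref{P:links}, $\Gamma_\s$ has finite index in its stabilizer. So an element $\gamma$ of the stabilizer has a power in $\Gamma_\s$. By neatness $\gamma$ is unipotent, and then $\log\gamma\in\cL_\s$. Thus the stabilizer is $\Gamma_\s$. By Proposition \ref{P:links} again, for large $n$ the only elements linking two points of $B_n$ lie in $\Gamma_\s$. In particular $\orb(u)$ is simple for all $u\in B_n$.

Let $\fg^{p,q}$ be the Deligne splitting of $(W(\s),F)$, and put $\mathfrak q=\bigoplus_{p<0}\fg^{p,q}$. The map $\zeta\mapsto\exp(\zeta)F$ identifies $\mathfrak q$ with an open subset of $\check D$. Since $\s\subset\fg^{-1,-1}$, there is a linear projection $\pi:\mathfrak q\to\s_\bC$ killing $[\mathfrak q,\mathfrak q]$. Put $\cS_F=\exp(\ker\pi)F$. Then $(a,F')\mapsto\exp(a)F'$ is an isomorphism $\s_\bC\times\cS_F\to\exp(\mathfrak q)F$. Hence
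\[
  \orb:\ B_n\cap(T_\s\times\cS_F)\ \to\ \cX
\]
is injective. These maps are our charts. The retraction
\[
  \varrho(q,\exp(a)F')\ =\ (\mathbf e(a)q,F')\,,\qquad F'\in\cS_F\,,
\]
commutes with $\orb$.

To compare charts, let $u$ be a point of this chart. Write $\orb(u)=(\tau,Z_1)$ and take $F_1\in Z_1$. Split $\cL_\s=\cL_\tau\oplus\cL'$. Near $u$, the space $T_\s\times\cS_F$ is $T_\tau\times(\cL'_\bC/\cL')\times\cS_F$. The slice $\cS_{F_1}$ is transverse to the orbits of $\tau_\bC$, so its projection to $\cL'_\bC\times\cS_F$ is locally biholomorphic at $F_1$. It follows that $\varrho:T_\tau\times\cS_{F_1}\to T_\s\times\cS_F$ is a local isomorphism of log analytic spaces at $(0_\tau,F_1)$. It sends this point to $u$, matches $\tilde E_\tau$ with $\tilde E_\s$, and commutes with $\orb$. The construction is $\Gamma$--equivariant, so the charts form an atlas.

The charts with $\s=0$ give $\Gamma\bs D$, which is dense. The separation statement is Proposition \ref{P:links}(ii). \qed

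\medskip
On flags, the transition maps act by holomorphically varying elements of $G_\bC$. Hence $\Lambda$, which is equivariant on $\check D$, extends to $\cX$.

\section{Extending the period map by finite subdivisions}\label{S:subdiv}

As in \cite{DR,DT}, we subdivide the local monodromy cones and blow up accordingly.

\subsection{Links at infinity}

Fix a smooth projective completion $\tilde S\supset S$ with simple normal crossing boundary. Cover it by the interiors of finitely many closed coordinate polydiscs $\Delta_\alpha$. On each, write $\Phi=\exp(\sum z_iN_i)\psi$ as in (A4). Let $\s_\alpha$ be the cone spanned by the $N_i$, and $\s_{\alpha,J}$ the cone spanned by those with $i\in J$. A point $s\in\Delta_\alpha$, with $J=J(s)=\{i\,|\,q_i(s)=0\}$, has the nilpotent orbit
\[
  \nu_\alpha(s)=(\s_{\alpha,J},Z_\alpha(s))\,,\qquad
  Z_\alpha(s)=\exp\Big((\s_{\alpha,J})_\bC+\sum_{i\notin J}z_iN_i\Big)\psi(s)\,.
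\]
It is defined modulo the local monodromy group $\Gamma_\alpha=\exp(\sum\bZ N_i)$.

\begin{lemma}\label{L:E}
There is a finite set $\Xi\subset\Gamma$ such that $\gamma\in\Gamma_\alpha\Xi\Gamma_\beta$ whenever some $\nu_\alpha(s)$ is linked to some $\gamma\nu_\beta(s')$.
\end{lemma}

\begin{proof}
Otherwise there are links $(s_n,s_n',\gamma_n)$, with $s_n\to s$ and $s'_n\to s'$, and with the $\gamma_n$ in distinct double cosets. Move a common flag far along a common interior vector. This gives
\[
  \exp\big(\textstyle\sum z_{n,i}N_i\big)\psi(s_n)\ =\ \gamma_n\exp\big(\sum z'_{n,i}N'_i\big)\psi'(s'_n)\,.
\]
Here $e^{2\pi\bi z_{n,i}}=q_i(s_n)$ if $q_i(s_n)\ne0$, and $\im z_{n,i}\ge n$ otherwise; likewise for $z'$. We may assume that the real parts converge. For $i\notin J(s)$ the $z_{n,i}$ converge. For $i\in J(s)$ we have $\im z_{n,i}\to\infty$ and $\df_i(\psi(s_n))=O(|q_i(s_n)|)$. So both sides come from tame sequences, and Theorem \ref{T:finite} gives a contradiction.
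\end{proof}

We take $\Xi$ symmetric and containing $1$.

\subsection{Counting intersections}

\begin{lemma}\label{L:rat}
The intersection of two rational nilpotent cones is rational.
\end{lemma}

\begin{proof}
Let $c\in\s_\bR\cap\s'_\bR$. By Dirichlet's theorem there are arbitrarily large $n$ with $nc+\epsilon\in\cL_\s$ and $nc+\epsilon'\in\cL_{\s'}$, where $\epsilon$ and $\epsilon'$ are arbitrarily small. Since $c$ commutes with both, $\exp(\epsilon)\exp(-\epsilon')\in\Gamma$. Discreteness gives $\epsilon=\epsilon'$. So $\cL_\s\cap\cL_{\s'}$ spans $\s_\bR\cap\s'_\bR$.
\end{proof}

The next lemma is a form of Looijenga's Siegel property \cite{Lo}.

\begin{lemma}\label{L:siegel}
Let $\rho$ and $\rho'$ be rational cones admitting nilpotent orbits. Only finitely many isomorphisms $g:\rho_\bR\to\rho'_\bR$ are induced by $\Gamma$ and satisfy $g\rho^\circ\cap\rho'^\circ\ne\emptyset$.
\end{lemma}

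\begin{proof}
Such a $g$ maps $C(\rho)$ to $C(\rho')$ and $\cL_\rho$ to $\cL_{\rho'}$. Let $P$ be the set of integral linear forms that are nonnegative on $C(\rho)$. By Lemma \ref{L:cone} it spans the dual of $\rho_\bR$. Call a basis $\ell_1,\ell_2,\ldots$ in $P$ \emph{minimal at} $x\in\rho^\circ$ if each $\ell_i$ minimizes $\ell(x)$ on $P\setminus\mathrm{span}(\ell_1,\dots,\ell_{i-1})$.

Evaluation on generators of $\rho$ embeds $P$ in some $\bZ^k_{\ge0}$. So minimal bases exist, and $\ell_i$ is a minimal element of $P\setminus\mathrm{span}(\ell_1,\dots,\ell_{i-1})$ for the product order. By Dickson's lemma only finitely many bases are minimal at some point of $\rho^\circ$. The same holds for $\rho'$. Finally, $g^*$ takes a basis minimal at $gx$ to a basis minimal at $x$.
\end{proof}

A \emph{move} is a map $\Ad_\gamma:\s_\alpha\cap\Ad_\gamma^{-1}\s_\beta\to\s_\beta$ with $\gamma\in\Xi$. We regard it as a partially defined map of $\bigsqcup\s_\alpha$. A \emph{chain} is a composite of moves. By Lemma \ref{L:rat}, its domain is a rational cone.

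\begin{lemma}\label{L:chains}
There are only finitely many chains.
\end{lemma}

\begin{proof}
We use descending induction on the dimension $j$ of the domain. Let $h_m\cdots h_1$ have domain $\rho$ of dimension $j$. Put $g_l=h_l\cdots h_1$, and let $L_l$ be the span of
\[
  g_l(\rho)\ =\ \mathrm{image}(g_l)\cap\mathrm{domain}(h_m\cdots h_{l+1})\,.
\]
We claim that $L_l$ lies in a finite set independent of the chain. If both cones on the right have dimension $>j$, this is the induction hypothesis. Suppose that the second has dimension $j$. Then $L_l$ is spanned by the domain of the shortest composite $h_{l'}\cdots h_{l+1}$ with $j$--dimensional domain. That composite is an identity, or a chain with larger domain followed by one move. So there are finitely many possibilities. If the first cone has dimension $j$, argue with the inverse chain.

Let $\s_{\alpha_l}$ be the cone containing $g_l(\rho)$. Apply Lemma \ref{L:siegel} to the cones $L_l\cap\s_{\alpha_l}$. It shows that the linear maps $g_l:L_0\to L_l$ lie in a finite set. So does $\rho=\bigcap_l g_l^{-1}(\s_{\alpha_l})\subset L_0$.
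\end{proof}

\subsection{Finite subdivision}

Let $\Sigma_\alpha$ be a rational subdivision of $\s_\alpha$ in which each $\s_{\alpha,J}$ is a union of cones. A nilpotent orbit $(\tau,Z)$ \emph{refines} $\nu_\alpha(s)$ if $\tau\in\Sigma_\alpha$, $\tau^\circ\subset\s_{\alpha,J(s)}^\circ$ and $Z\subset Z_\alpha(s)$. Let $\cK$ be the set of $\Gamma$--translates of all such orbits. We call the system $(\Sigma_\alpha)$ \emph{compatible} if any two linked members of $\cK$ are equal.

\begin{proposition}\label{P:subdiv}
A compatible system exists.
\end{proposition}

\begin{proof}
Cut each $\s_\alpha$ by finitely many rational hyperplanes, so that its faces, the $\s_{\alpha,J}$, and the domains of all chains are unions of cells. Let $A(x)$ be the relatively open cell containing $x$. Set $c(x)=\bigcap_g g^{-1}A(gx)$, where $g$ runs over the chains defined at $x$.

The same chains are defined at all points of $A(x)$. So the $c(x)$ form a finite partition into relatively open rational convex cones, and moves carry them to one another. If $x_0$ lies in the closure of $c(x)$, then $A(gx_0)$ lies in the closure of $A(gx)$ for each $g$ defined at $x$. Hence the closure of each $c(x)$ is a union of members of the partition.

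For each nonzero member $c$, let $b_c$ be the sum of the primitive elements of $\cL$ on the extremal rays of $\overline c$. Let $\Sigma_\alpha$ be the barycentric subdivision with vertices $b_c$. Moves preserve it. Thus, for $\gamma\in\Xi$, two cones $\tau\in\Sigma_\alpha$ and $\tau'\in\Sigma_\beta$ with $\tau^\circ\cap\Ad_\gamma\tau'^\circ\ne\emptyset$ satisfy $\tau=\Ad_\gamma\tau'$.

A link between members of $\cK$ gives a link between the orbits they refine. By Lemma \ref{L:E}, linked members therefore have the same cone $\tau$. Being orbits of $\exp(\tau_\bC)$ that meet, they are equal.
\end{proof}

\subsection{Proof of Theorem \ref{T:extend}}\label{S:ext}

The construction works for any compatible system.

For each $\tau\in\Sigma_\alpha$, the set $\{y\ge0\,|\,N(y)\in\tau\}$ is given by finitely many integral inequalities $\ell(y)\ge0$. Write $\ell=\ell^+-\ell^-$ with $\ell^\pm\ge0$, and let $D_i\subset\tilde S$ be the boundary component with local equation $q_i=0$. Let $\olS\to\tilde S$ be a projective log resolution, an isomorphism over $S$, of all the ideals
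\[
  \mathcal O\big(-\textstyle\sum\ell_i^+D_i\big)+\mathcal O\big(-\sum\ell_i^-D_i\big)\,.
\]

Let $\bar s\in\olS$ lie over the interior of $\Delta_\alpha$. Near $\bar s$ write $q_i=(\hbox{unit})\prod_j\bar q_j^{\,m_{ij}}$. The local monodromy logarithms are $\bar N_j=N(m_j)$, where $m_j=(m_{ij})_i$. As the ideals have become principal, no $\ell$ takes both signs on the $m_j$. So all the $\bar N_j$ lie in the cone $\tau\in\Sigma_\alpha$ with $\sum\bar N_j\in\tau^\circ$. Writing $\Phi=\exp(\sum\bar z_j\bar N_j)\bar\psi$, we obtain a holomorphic log map
\[
  \big(\mathbf e(\textstyle\sum\bar z_j\bar N_j),\ \bar\psi\big)
\]
from a neighborhood of $\bar s$ to $T_\tau\times\check D$.

Consider a nearby point, lying over $s'\in\Delta_\alpha$, and let $\tau'$ be the associated face of $\tau$. The sum of the $\bar N_j$ with $\bar q_j=0$ lies in both $\tau'^\circ$ and $\s^\circ_{\alpha,J(s')}$. Since $\s_{\alpha,J(s')}$ is a union of cones, $\tau'^\circ\subset\s^\circ_{\alpha,J(s')}$. So the map takes values in $\tilde E_\tau$, and its value refines $\nu_\alpha(s')$.

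Members of $\cK$ are simple. Composing with $\varrho$ therefore extends $\Phi$ to a morphism into $\cX$ near $\bar s$. Distinct classes in $\cK$ have disjoint neighborhoods by Theorem \ref{T:space}, and $S$ is dense. So the local extensions agree and define $\olPhi$.

Each pair of points of $\olp$, equal or not, has neighborhoods $U$ and $U'$ such that any two distinct points $u\in U$, $u'\in U'$ can be separated. Since $\olp$ is quasi-compact, there is an open set $X_0\supset\olp$ with $X_0\times X_0$ covered by such products. Thus $X_0$ is Hausdorff. A point of $D$ is linked only to itself, so $X=X_0\cup(\Gamma\bs D)$ is Hausdorff too.

Finally, let $B$ be a compact neighborhood in $\olp$ of a point $x$, contained in one chart. On $B$ the strong topology agrees with that of $T_\s\times\cS_F$. So over a small neighborhood of $x$ in $T_\s\times\cS_F$, the holomorphic map $\olPhi^{-1}(\mathrm{int}\,B)\to T_\s\times\cS_F$ is proper. By Remmert's theorem $\olp$ is a reduced compact complex space. It is dominated by a projective variety, so it is Moishezon, and hence an algebraic space \cite[7.3]{Ar}. \qed

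\section{Projectivity}\label{S:proj}

\subsection{The cone complex}

Take the barycentric system $(\Sigma_\alpha)$ of Proposition \ref{P:subdiv}. Glue the closed cones $\tau\in\Sigma_\alpha$ and $\tau'\in\Sigma_\beta$ by $\Ad_\gamma$ whenever $(\tau,Z)=\gamma(\tau',Z')$ for orbits refining some $\nu_\alpha(s)$ and $\nu_\beta(s')$. These identifications preserve the label $\dim c$ of each vertex $b_c$. So we obtain a finite cone complex $K$ in which every closed cone embeds.

The \emph{carrier} of $N\in K$ is the cone containing $N$ in its interior. The \emph{star} of a cone $\rho$ is the set of $N$ whose carrier contains $\rho$. Neighborhoods and compactness in $K\setminus0$ are understood modulo scaling.

The \emph{type} of $N$ is $\sum_k\mathrm{rank}\,N^k$, and the type of a cone is that of its interior points. The points of type $\le j$ form a subcomplex $K_j$; put $K_j^\sharp=K_j\setminus K_{j-1}$. Let $\s^\sharp$ be the set of points of $\s$ with the same type as $\s$. The filtration $W(N)$ varies continuously when the ranks are constant, so $\s^\sharp=\s\cap C(\s)$.

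\subsection{Covolume functions}

\begin{lemma}\label{L:levi}
Let $0\ne\xi\in\bigwedge^r\fg$. Then $\log|\xi|_p^2$ is plurisubharmonic along horizontal maps to $D$.

Suppose that $\xi$ spans $\bigwedge^r\fn$, where $\fn\subset\fg$ is an $r$--dimensional subalgebra of nilpotent elements. Then the Levi form is positive on every nonzero horizontal vector induced by an element of $\fn_\bC$. On the vector induced by $B\in\fn\cap F_p^{-1}\fg$ it is at least $\epsilon|B|_p^2$, where $\epsilon>0$ depends only on $D$.
\end{lemma}

\begin{proof}
On a horizontal disc with Higgs field $\theta$, flatness of $\xi$ gives
\[
  \partial|\xi|^2=-2\langle\theta\xi,\xi\rangle\,,\qquad
  \partial\bar\partial|\xi|^2=2|\theta\xi|^2+2|\theta^*\xi|^2\,.
\]
By Cauchy--Schwarz, $\partial\bar\partial\log|\xi|^2\ge0$, with equality only if $\theta^*\xi\in\bC\xi$. In that case $\theta^*$ normalizes $\fn_\bC$. It then preserves the flag $V_\bC\supset\fn V_\bC\supset\fn^2V_\bC\supset\cdots$, so $\tr(\theta^*\zeta)=0$ for $\zeta\in\fn_\bC$. If $\zeta$ induces the tangent vector, this trace is $|\theta|^2$. Positivity follows.

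For the last assertion, move $p$ to a base point. The pairs $(\fn,B)$ with $|B|_p=1$ form a compact set, and a nonzero real nilpotent $B$ is not in $F_p^0\fg$.
\end{proof}

For a nonzero cone $\rho\in\Sigma_\alpha$, the group $\Gamma\cap\exp(W(\rho)_{-1}\fg)$ is a cocompact lattice in its Zariski closure $\exp(\fn_\rho)$ \cite[Chapter II]{Rag}. Let $\xi_\rho$ be the generator of $\bigwedge^{\mathrm{top}}\fn_\rho$, unique up to sign, whose volume equals the covolume of this lattice. It depends only on $W(\rho)$, and it is $\Gamma$--equivariant up to sign. In particular $\s_\alpha$ annihilates $\xi_\rho$.

The \emph{weight} of a vector for a filtration $W$ is the least $\ell$ such that it lies in $W_\ell$. Let $-\delta<0$ be the weight of $\xi_\rho$ for $W(\rho)$.

\begin{lemma}\label{L:u}
Let $N\in\s_\alpha$ lie in the star of $\rho$. Choose $s\in\Delta_\alpha$ with $N\in\s^\circ_{\alpha,J(s)}$, and $F\in Z_\alpha(s)$. Then $\xi_\rho$ has weight $-\delta$ for $W(N)$, and
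\[
  u_\rho(N)\ =\ -\frac1\delta\,\lim_{t\to\infty}\log\big(t^\delta|\xi_\rho|^2_{\exp(\bi tN)F}\big)
\]
is independent of $s$ and $F$. It defines a continuous function on the star of $\rho$ in $K$. The function $e^{u_\rho}$ is homogeneous of degree one, concave and nondecreasing on each cone.
\end{lemma}

\begin{proof}
Write $\xi=\xi_\rho$ and $J=J(s)$, and let $-\delta'$ be the weight of $\xi$ for $W(N)$. Let $\hat F$ be as in (A2), and let $\xi_0$ be the component of $\xi$ of weight $-\delta'$. Rescaling by the grading gives
\begin{equation}\label{E:split}
  c\ :=\ \lim_{t\to\infty}t^{\delta'}|\xi|^2_{\exp(\bi tN)F}\ =\ |\xi_0|^2_{\exp(\bi N)\hat F}\,.
\end{equation}
This is the squared Hodge norm of the class of $\xi$ in the graded variation on the stratum through $s$. The monodromy around that stratum centralizes $\s_{\alpha,J}\supset\rho$. By neatness it fixes $\xi$. So $c$ is constant along the stratum, by the theorem of the fixed part (A4).

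We compare with the center of $\Delta_\alpha$. Rescale the $q_i$ so that $\psi(0)$ is positive. Apply (A3) to $A_1=N$, $A_2=\sum N_i$ and $\psi(0)$, and put
\[
  f(t_1,t_2)\ =\ t_1^{\delta'}|\xi|^2_{\exp(\bi t_1A_1+\bi t_2A_2)\psi(0)}\,.
\]
Replace $\psi(0)$ by $\psi(s')$, where $q_i(s')=e^{-2\pi t_2}$ for $i\notin J$ and the other coordinates of $s'$ vanish. The limit as $t_1\to\infty$ then becomes $c$. By Lemma \ref{L:approx}, $f\to c$ when $t_2\to\infty$ and $t_1$ grows fast enough. Hence $c=|\xi_{(-\delta',-\delta')}|^2_{o_1}$, where the subscript gives the eigenvalues of $(Y_1,Y_2)$.

The function $\log f$ is convex in $t_2$ by Lemma \ref{L:levi}, and bounded above because $A_2\xi=0$. So it is nonincreasing. Thus $f(t,t)\le f(t,0)$ is bounded, and $\xi\in W^2_{-\delta'}$. Therefore $-\delta'$ is the weight of $\xi$ for $W(\s_\alpha)$. Taking $N\in\rho^\circ$ shows that $\delta'=\delta$.

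It also follows that $f\to c$ whenever $t_2$ and $t_1/t_2$ tend to infinity. Letting $t_2$ grow first shows that $u_\rho(N)$ is the radial limit of the function defined on $\s_\alpha^\circ$ by $\psi(0)$. That function is concave by \eqref{E:split} and Lemma \ref{L:levi}. Its exponential is homogeneous, hence concave and nondecreasing, and so extends continuously to the polyhedral cone $\s_\alpha$. When two cones are glued in $K$, their functions agree on the interior, since both can be computed from a common flag. By continuity they agree on faces.
\end{proof}

For $\s\supset\rho$, formula \eqref{E:split} extends $u_\rho$ to a smooth concave function on $C(\s)$. Its differentials are nonnegative on $C(\s)$. Fix one $\hat F$ for each $\s$, and write $|B|_N=|B|_{\exp(\bi N)\hat F}$. Let $u$ be the function on $K_j^\sharp$ that equals $u_\s$ on $\s^\sharp$, for each $\s$ of type $j$.

\begin{lemma}\label{L:est}
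There is $\epsilon>0$ such that the following hold for $N\in C(\s)$, $B\in\s_\bR$ and $v\in\s$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $|B|_N\le\epsilon$, then $N\pm B\in C(\s)$.
\item We have $-d^2u_N(B,B)\ge\epsilon|B|^2_N$ and $du_N(v)\ge\epsilon|v|_N$.
\item If $N\in\s^\sharp$ tends to $N_0\notin\s^\sharp$, then $u(N)\to-\infty$. If also $N_0+v$ has larger type than $N_0$, then $du_N(v)\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
By homogeneity of $D$, we have $\exp(\zeta)p\in D$, with comparable Hodge norms, whenever $|\zeta|_p$ is small. With Lemma \ref{L:cone} this gives (i).

For $\xi=\xi_\s$, the vector $\xi_0$ spans the top exterior power of the graded algebra of $\fn_\s$, which contains $\s_\bR$. So Lemma \ref{L:levi} gives the first inequality in (ii). For the second, integrate the first along $N+sv$ over an interval of length comparable to $1/|v|_N$, and use $du_{N+sv}(v)\ge0$.

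For (iii), take $w\in\s^\circ$. By (i) and (ii), $du_{N_0+sw}(w)\ge\epsilon^2/s$. So the continuous extension of $e^u$ to $\s$ vanishes at $N_0$. If $du_N(v)$ stays bounded along a sequence, then $N_0-\epsilon'v$ lies in the closure of $C(\s)$ for some $\epsilon'>0$. The cone spanned by $N_0-\epsilon'v$ and $v$ admits a nilpotent orbit, and its interior contains $N_0$ and $N_0+v$. By (A2) these have the same type.
\end{proof}

\subsection{A height function}\label{S:height}

A \emph{slope at} $\tau$ is a finite positive combination of differentials $(du_\rho)_N$, with $0\ne\rho\subset\tau$ a face and $N\in\tau^\circ$. It is a linear form on each cone $\s\supset\tau$ of the same type as $\tau$, and it is nonnegative on $C(\s)$.

A continuous function $M$ on an open subset of $K\setminus0$, or of $K_j^\sharp$, is \emph{admissible} if:
\begin{itemize}
\item $M(tN)=M(N)+\log t$, and $M$ is locally concave on each cone;
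\item $M$ is smooth on each $\s^\sharp$, and $dM_N$ is a slope at the carrier of $N$.
\end{itemize}
It is \emph{strictly admissible} if in addition its Hessian is negative definite. Then $e^M$ is strictly concave transversally to the rays.

\begin{proposition}\label{P:height}
There is a continuous function $\varphi$ on $K$, positive away from $0$, that is concave and rational piecewise linear on each cone, with the following property. Suppose that $\varphi$ equals a linear form $\ell$ on an open subset of a cone $\tau\ne0$. Then there is a slope $\mu$ at $\tau$, containing a term $(du_\tau)_N$, such that $\mu=\ell$ on $\tau$, and $\mu>\varphi$ on $\s\setminus\tau$ for every cone $\s\supset\tau$ of the same type.
\end{proposition}

The functions $u$ for different types need not match at the boundary, so we interpolate slowly between them. We use the regularized maximum of width $R$ \cite[I.5.18]{De}. It is smooth, convex and nondecreasing, and commutes with adding a constant to all arguments. Its second derivatives are $O(1/R)$. An argument may be omitted when it is \emph{dominated}, meaning that another exceeds it by more than $2R$. Changing signs gives a regularized minimum.

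The first step is a patching argument in the manner of Richberg.

\begin{lemma}\label{L:rich}
Let $U$ be strictly admissible on $K_i^\sharp$, and let $A\subset K_i^\sharp$ be compact. There is an admissible function $M$ on a neighborhood of $A$ in $K$ such that $M$ and $dM$ are arbitrarily close to $U$ and $dU$ on $A$.
\end{lemma}

\begin{proof}
Let $N_0\in A$ have carrier $\tau$. Write $d(e^U)_{N_0}=\sum c_k(d\phi_k)_{N_k}$, with $c_k>0$, $\phi_k=e^{u_{\rho_k}}$ and $N_k\in\tau^\circ$. On the star of $\tau$, let $\phi_k^t$ be the function of degree one that equals $1$ on
\[
  \{N\ |\ \phi_k(N_k+N/t)=\phi_k(N_k)+1/t\}\,.
\]
It is concave. Its differential at $N$ is a positive multiple of $d\phi_k$ at a point $N_k+sN$, and this point has the same carrier as $N$. So $f=\log\sum c_k\phi_k^t$ is admissible. As $t\to\infty$, the function $e^f$ converges locally in $C^1$ to $d(e^U)_{N_0}$ on the cones of type $i$.

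Take a small neighborhood $O$ of $N_0$ with closure in the star. By strict concavity $d(e^U)_{N_0}>e^U$ on $K_i\cap\partial O$. Take $t$ large and subtract a small constant from $f$. Then $f>U$ on $K_i\cap\partial O$, $f(N_0)<U(N_0)$, and $f$ is $C^1$--close to $U$ on $K_i\cap O$.

Finitely many of the sets $\{f<U\}\cap O$ cover $A$. Let $M$ be the regularized minimum, of small width, of those $f$ whose set $O$ contains the given point. Near $A$, each $f$ can be omitted along $\partial O$. So $M$ is admissible near $A$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:height}]
A finite set $\cV\subset K\setminus0$ of rational points defines a function, concave and rational piecewise linear on each cone $\s$, by
\[
  \varphi(N)\ =\ \max\Big\{\sum a_v\ \Big|\ a_v\ge0\,,\ \ N-\sum_{v\in\cV\cap\s}a_vv\in\s\Big\}\,.
\]
By induction on $j$ we construct $\cV\subset K_j$, with $\varphi>0$ on $K_j\setminus0$, and strictly admissible functions $U_i$ on $K_i^\sharp$ for $i\le j$. Each $U_i$ will tend to $-\infty$ at $K_{i-1}$, and each $(dU_i)_N$ will contain the term $du_N$. We also require that, for some $\eta>1$,
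\begin{equation}\label{E:star}
  \varphi(N)\,(dU_i)_N(v)\ \ge\ \eta
\end{equation}
whenever $\s$ has type $i\le j$, $N\in\s^\sharp$, and $v\in\cV\cap\s$ is not in the carrier of $N$. Suppose this is done for $j-1$. Fix $c>0$ and $\eta'$ with $1<\eta'<(1-c)\eta$, and fix $R$ large in terms of $c$.

\smallskip
\emph{Step 1: extending $U_i$.} Let $i<j$ and let $A_i\subset K_i^\sharp$ be compact. Let $M_i$ be a close approximation to $U_i$ from Lemma \ref{L:rich}. We claim that, on a small neighborhood $O_i$ of $A_i$,
\begin{equation}\label{E:star2}
  \varphi(N)\,\big((1-c)\,dM_i+c\,du\big)_N(v)\ \ge\ \eta'
\end{equation}
for $\s$ of type $j$, $N\in\s^\sharp\cap O_i$, and $v\in\cV\cap\s$ outside the carrier of $N$.

To see this, let $N$ tend to $N_0\in A_i$. If $N_0+v$ has type $>i$, use Lemma \ref{L:est}(iii). Otherwise $N_0$ and $v$ lie in a face of type $i$, and $v$ is outside the carrier of $N_0$. Concavity and continuity give $\liminf(dM_i)_N(v)\ge(dM_i)_{N_0}(v)$, so \eqref{E:star} applies.

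\smallskip
\emph{Step 2: defining $U_j$.} For $i=1,\dots,j-1$ we choose terms $M_i+C_i$, defined near the closures of the sets $O_i$. We require that $O_1,\dots,O_i$ cover $K_i$. We also require that the term of index $i'\le i$ be dominated at each point of $K_i\cap\partial O_{i'}$, by a term whose open set contains that point.

Suppose that the terms of index $<i$ are chosen. The points of $K_i\cap\partial O_{i'}$ where domination fails form a compact subset of $K_i^\sharp$. Choose $C_i$ so that $U_i+C_i-1$ dominates there. Since $U_i\to-\infty$ at $K_{i-1}$, there is a larger compact set $A_i\subset K_i^\sharp$ outside of which $U_i+C_i+1$ is dominated. Take $M_i$ and $O_i$ from Step 1, with $|M_i-U_i|<1$ on $K_i\cap\overline{O_i}$. This meets both requirements.

Add a last term $u+C_j$ on $K_j^\sharp$, choosing $C_j$ in the same way. The regularized maximum $M$ of all the terms, of width $R$, is smooth on each $\s^\sharp\subset K_j^\sharp$. Put
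\[
  U_j\ =\ (1-c)M+cu\,.
\]
The differential of each term at $N$ is nonnegative on $C(\s)$ and takes the value $1$ on $N$. By Lemma \ref{L:est}(i), its value on $B$ is at most $|B|_N/\epsilon$ in absolute value. Hence $d^2M_N(B,B)\le C|B|_N^2/R$, with $C$ independent of the choices. By Lemma \ref{L:est}(ii) and the choice of $R$, the function $U_j$ is strictly admissible. It tends to $-\infty$ at $K_{j-1}$.

Outside a compact set $A\subset K_j^\sharp$ the last term is dominated, and $dM$ is a convex combination of the $dM_i$. There \eqref{E:star2} gives \eqref{E:star} for $U_j$, with constant $\eta'$.

\smallskip
\emph{Step 3: enlarging $\cV$.} Put $h=\lambda e^{U_j}$, extended by zero to $K_{j-1}$. Choose $\lambda$ so large that $dh_N(v)\ge2$ for $N\in A$ and all $v\in\cV$ in a cone of type $j$ containing $N$.

For $v\in K_j^\sharp$, let $r(v)$ be the minimum of $h(N+v)-h(N)$. Here $N$ runs over the unit vectors, in cones of type $j$ containing $v$, whose carrier does not contain $v$. Strict concavity gives $r(v)>h(v)$. Concavity gives $dh_N(v)\ge r(v)$ for those $N$ that have type $j$.

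The set $\{\varphi\le h\}\subset K_j^\sharp$ is compact. Let $N_1$ be a point of it, scaled so that $h(N_1)=1$, and let $\tau$ be its carrier. Choose a rational $v\in\tau^\circ$ so close to $N_1$ that $r(v)>1$, and with $N_1-v\in\tau^\circ$. Adding $v$ to $\cV$ makes $\varphi>h$ near $N_1$. After finitely many additions, $\varphi>h$ on $K_j^\sharp$, and nothing has changed on $K_{j-1}$. Now $\varphi(N)(dU_j)_N\ge dh_N$ on each cone. So \eqref{E:star} holds, for a smaller $\eta>1$, for both the old and the new points of $\cV$. This completes the induction.

\smallskip
\emph{Step 4: the slopes.} Let $\tau$ have type $j$, and let $\ell$ be as in the statement. Then $\ell\ge\varphi>0$ on $\tau\setminus0$. Let $N\in\tau^\sharp$ maximize $U_j$ on $\tau\cap\{\ell=1\}$, and put $\mu=(dU_j)_N$. Then $\mu\le\ell$ on $\tau$, with equality on the carrier of $N$.

Since $\varphi(N)\le1$, \eqref{E:star} gives $\mu(v)>1$ for all $v\in\cV\cap\s$ outside that carrier. But $\tau_\bR$ is spanned by the points $v\in\cV\cap\tau$ with $\ell(v)=1$. So the carrier is $\tau$, and $\mu=\ell$ on $\tau$. Finally, $\mu$ is positive on $\s\setminus0$, at least $1$ on $\cV\cap\tau$, and greater than $1$ on $\cV\cap(\s\setminus\tau)$. Hence $\mu>\varphi$ on $\s\setminus\tau$.
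\end{proof}

\subsection{The boundary divisor}

Subdivide the cones of $K$ into the domains of linearity of $\varphi$, and scale $\varphi$ to be integral. The induced system $(\Sigma'_\alpha)$ is compatible. Indeed, if two refined orbits are linked, so are the orbits of their carriers. These carriers are then equal and are identified in $K$. From now on, $\olS$, $X$ and $\olp$ are those given by \S\ref{S:ext} for $(\Sigma'_\alpha)$.

An orbit $(\kappa,Z)$ representing a point of $\olp$ thus has a well-defined carrier $\tau\supset\kappa$ and a map $\tau\to K$. Also $(\tau,\exp(\tau_\bC)Z)$ is a nilpotent orbit. By the local form of $\olPhi$ and its properness, the data at nearby points of $\olp$ are the restrictions to faces. So the monomials $q^{\varphi|_\kappa}$ define an effective Cartier divisor $E$ on $\olp$, with support the boundary.

Let $\wp_1\subset\olp$ be closed and irreducible, and let $P\to\wp_1$ be a projective resolution. Let $\kappa$ be the cone at a general point, and $P^\circ\subset P$ the open set where the cone is no larger. Call $\wp_1$ \emph{flat} if the Hodge structures on the graded pieces of $W(\kappa)$ are locally constant on $P^\circ$.

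\begin{lemma}\label{L:flat}
If $\wp_1$ is flat, of dimension $n>0$, then $-E$ is nef on $\wp_1$ and $(-E)^n\cdot\wp_1>0$.
\end{lemma}

\begin{proof}
Flatness and $n>0$ force $\kappa\ne0$. Let $\tau$ be the carrier of $\kappa$, and put $W=W(\kappa)$. Fix $z_0\in P$, with cone $\kappa_0\supset\kappa$ and carrier $\s\supset\tau$. In a chart, the orbit at a nearby $z\in P^\circ$ is generated by $\exp(a(z))F(z)$. Here $F$ is holomorphic near $z_0$, and $a(z)\in(\kappa_0)_\bC$ is multivalued and defined modulo $\kappa_\bC$. This family is horizontal by (A4), as one checks at a general point by lifting to $\olS$.

\smallskip
\emph{Step 1: $W(\s)=W$.} The monodromy of a punctured disc in $P^\circ$ centered at $z_0$ is $\exp(M)$, with $M\in\kappa_0^\circ$. It is unipotent and preserves the polarized graded Hodge structure. So it acts trivially on the graded pieces, and $W(\s)=W(\kappa_0)=W$ by (A2).

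Let $\hat F$ be the splitting of $F(z_0)$. By Lemma \ref{L:orbit} the graded pieces of $F(z)$ vary continuously, so they are constant. Thus $F(z)=\exp(\zeta(z))\hat F$, with $\zeta$ holomorphic and valued in $W_{-1}\fg_\bC$. In particular, subvarieties of $\wp_1$ are flat.

\smallskip
\emph{Step 2: potentials.} Let $\rho\ne0$ be a face of $\tau$, and let $N\in\tau^\circ$. Put $s=t^{-1/2}$ and rescale by the grading of $\hat F$. For $a\in\s_\bC$ this gives
\begin{equation}\label{E:g}
  \tfrac1\delta\log\big(t^\delta|\xi_\rho|^2_{\exp(\bi tN+a)F(z)}\big)\ =\ g(s,z,s^2a)\,,
\end{equation}
with $g$ real analytic near $(0,z_0,0)$ and $g(0,z,b)=-u_\rho(N+\im b)$. The squared Hodge norm is a rational function of $t$, so $g(s,z,0)$ has no term linear in $s$. Therefore
\[
  \lim_{t\to\infty}t\big(g(s,z,s^2a)+u_\rho(N)\big)\ =\ H_0(z)-(du_\rho)_N(\im a)\,,
\]
locally uniformly, with $H_0$ smooth. This limit depends only on the flag $\exp(a)F(z)$, and it is $\Gamma$--equivariant. By Lemma \ref{L:levi} it is plurisubharmonic on our family over $P^\circ$. Taking positive combinations, each slope $\mu$ at $\tau$ gives such a potential $H_\mu=H_0-\mu(\im a)$.

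\smallskip
\emph{Step 3: the Chern class.} Let $\mu$ be the average of the slopes of Proposition \ref{P:height}, over the maximal domains of linearity in $\tau$ that contain $\kappa$. Then $\mu\ge\varphi$ on $\kappa_0$, with equality exactly on $\kappa$. Write $\ell_0=\varphi|_{\kappa_0}$. The function
\[
  w\ =\ H_\mu+\ell_0(\im a)\ =\ H_0+\tfrac1{2\pi}\log|q^{\mu-\ell_0}|
\]
is invariant under $\kappa_\bC$. Giving the generator $q^{\ell_0}$ the norm $e^{-2\pi w}$ defines a singular metric on the pullback of $\mathcal O(-E)$ to $P$. Its curvature gives
\begin{equation}\label{E:c1}
  c_1(-E)\ =\ [\Omega]+[\Theta]\,,
\end{equation}
where $\Omega$ is a smooth semipositive form and $\Theta$ is an effective real divisor with support $P\setminus P^\circ$. Applied to the curves in $\wp_1$, this shows that $-E$ is nef.

Suppose that $P^\circ\ne P$. The image of $P\setminus P^\circ$ is cut out by a monomial on each local branch of $\wp_1$. So some component of $\Theta$ maps onto a divisor of $\wp_1$. By induction on $n$ we get $(-E)^n\ge(-E)^{n-1}\cdot\Theta>0$.

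\smallskip
\emph{Step 4: the case $P^\circ=P$.} Now each linear form $\ell$ on $\kappa_\bR$ defines a real class $L_\ell$ on $P$, linearly in $\ell$, and $-E=L_{\mu|_\kappa}$. By Step 2, the restriction of any slope gives a nef class. The slope $\mu$ contains a term $(du_\tau)_N$, and $N\mapsto(du_\tau)_N$ is an open map by Lemma \ref{L:est}(ii). So $-E-\epsilon L_\ell$ is nef for any $\ell$ and small $\epsilon$. It suffices to find one big $L_\ell$.

Let $\xi'$ span $\bigwedge^{\mathrm{top}}W_{-1}\fg$. The monodromy on $P$ acts on the graded pieces through a compact group, so it preserves $\Psi=\log|\xi'|^2$. By Step 1 and Lemma \ref{L:levi}, the function $(a,z)\mapsto\Psi(\exp(a)F(z))$, for $a\in\kappa_\bC$ deep in the cone, is plurisubharmonic. It is strictly so wherever $P\to\wp_1$ is an immersion.

Fix $N\in\kappa^\circ$. By the analogue of \eqref{E:g}, the function $y\mapsto\Psi(\exp(\bi ty)F(z))$ converges smoothly near $N$, up to a constant, as $t\to\infty$. The limit has positive definite Hessian and is independent of $z$. Let $-\ell$ be its differential at $N$. Since $P$ is compact, we can fix $t$ so large that
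\[
  w'(z)\ =\ t\,\min_{y\hbox{\scriptsize\ near }N}\big(\Psi(\exp(\bi ty)F(z))+\ell(y)\big)
\]
is attained at a unique nondegenerate critical point, for all $z$. The Levi form of $w'$ is a positive multiple of a Schur complement of that of $\Psi$; this is Kiselman's minimum principle. So it is semipositive, and positive at a general point. Replacing $F$ by $\exp(a)F$ changes $w'$ by $-\ell(\im a)$. Hence this form represents a positive multiple of $L_\ell$, and $L_\ell$ is nef and big.
\end{proof}

\subsection{Proof of Theorem \ref{T:proj}}

The pullback of $\Lambda$ to $\olS$ is the canonical extension. By (A5), $\Lambda$ is nef on $\olp$.

\begin{lemma}\label{L:big}
For each irreducible closed $\wp_1\subset\olp$ of positive dimension, $m\Lambda-E$ is big on $\wp_1$ for $m\gg0$.
\end{lemma}

\begin{proof}
Choose a smooth projective $P\to\olS$ that is generically finite onto $\wp_1$. Its general point maps to an open stratum of $\olS$. Let $P^*$ be the preimage of that stratum; we may assume that $P\setminus P^*$ has normal crossings. The graded variation on $P^*$ has monodromy the image of a subgroup $\Gamma_1\le\Gamma$.

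By (A4), the Zariski closure $H$ of this image is reductive. So $H$ is the stabilizer of its invariant tensors, and these form constant Hodge substructures. It follows that the derived algebra $\fh$ of $\mathrm{Lie}\,H$ is a subvariation of the endomorphisms. It also follows that the Higgs field $\theta$ takes values in $\fh_\bC$. Thus $\theta$ and the Higgs field $\ad\theta$ of $\fh$ vanish on the same tangent vectors, and $|\ad\theta|\le C|\theta|$.

Let $H_1$ be the Zariski closure of $\Gamma_1$. Consider the closure of the image of $\Gamma_1$ in the quotient of $H_1$ by its radical. By Auslander's theorem \cite[8.24]{Rag}, its identity component is solvable. That component is normalized by a Zariski dense subgroup, so it is trivial. The kernel of $H_1\to H$ is unipotent. Hence the monodromy of $\fh$ is discrete. It is also neat, and unipotent at infinity.

So Theorem \ref{T:extend} applies to $\fh$. After blowing up $P$, we get a morphism $f$ from $P$ onto a compact algebraic space. By (A5), the Griffiths bundle $\Lambda_\fh$ is the pullback of a big line bundle under $f$, and $C'\Lambda-\Lambda_\fh$ is pseudo-effective for some $C'$. The components of a general fibre of $f$ map generically finitely onto flat subvarieties of $\olp$. By Lemma \ref{L:flat}, $-E$ is big relative to $f$. Therefore $m\Lambda_\fh-E$ is big for large $m$, and so is $mC'\Lambda-E$.
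\end{proof}

We now show, by Noetherian induction on closed subsets $\wp_1\subset\olp$, that $m\Lambda-E$ is ample on $\wp_1$ for $m\gg0$. We may take $\wp_1$ irreducible. By Lemma \ref{L:big}, on a projective resolution of $\wp_1$, some $m_0\Lambda-E$ is $\bQ$--linearly equivalent to an ample divisor plus an effective one. Let $\wp_2\subsetneq\wp_1$ be the image of the union of that effective divisor and the exceptional locus.

Take $m\ge m_0$ so large that $m\Lambda-E$ is ample on $\wp_2$. Since $\Lambda$ is nef, $m\Lambda-E$ is big on every subvariety of $\wp_1$ not contained in $\wp_2$. So it is nef, and has positive top self-intersection on every subvariety. It is therefore ample, by the Nakai--Moishezon criterion for algebraic spaces \cite[3.11]{Ko2}. \qed

\section{Proof of Theorem \ref{T:finite}}\label{S:proof}

The idea is that elements of $\cL$ of small Hodge norm generate a unipotent subgroup of $\Gamma$. So their brackets lie in $\cL$, up to a fixed multiple, and horizontality limits how small those brackets can be. The induction on scales is modeled on that of Cattani--Deligne--Kaplan \cite{CDK}.

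Take a tame sequence in normal form, with $N_i\in\cL$. By Lemma \ref{L:approx},
\begin{equation}\label{E:norm}
  |\zeta|_{p_n}\ \asymp\ |\Ad(e_1)\zeta|\,.
\end{equation}
So $|\cdot|_{p_n}$ and $|\cdot|$ differ by at most a power of $t_1$. For $i\in I_1$, (A1) and tameness give
\begin{equation}\label{E:Ni}
  |N_i|_{p_n}=O(t_1^{-1})\,,\qquad \dist(N_i,F_{p_n}^{-1}\fg)=O(t_1^{-\infty})\,.
\end{equation}

\subsection{Some technical lemmas}

Call $(N,o)$ \emph{split} if $(W(N),e^{-\bi N}o)$ is an $\bR$--split mixed Hodge structure polarized by $N$.

\begin{lemma}\label{L:sl2}
Let $(N,o)$ be split, and put $W=W(N)$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $v\in F_o^{-j}\fg$ is real and $[N,v]\in W_{-2j-2}$, then $[N,v]=0$.
\item Let $(M,o)$ be split, with $[N,M]=0$, $M\in W_{-2}$ and $N\in W(M)_{-2}$. Then $M=N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fg^{p,q}$ be the Deligne splitting of $(W,F)$, where $F=e^{-\bi N}o$.

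(i) Let $v_a$ be the component of $v$ in $\fg^{a,a}$; it is real. By hypothesis $[N,v_a]=0$ for $a>-j$. So the $(-j-1,-j-1)$--component of $e^{-\bi\ad N}v\in F^{-j}\fg$ is $v_{-j-1}-\bi[N,v_{-j}]$. It vanishes, and hence $[N,v_{-j}]=0$.

The vector $[N,v]$ is real and lies in $F_o^{-j-1}\fg$. So its class in $\mathrm{Gr}^W_{-2j-2}$ has type $(-j-1,-j-1)$, and equals the class of $[N,v_{-j}]=0$. Thus $[N,v]\in W_{-2j-3}$, and it vanishes by (A2).

(ii) The vector $M$ is real and lies in $F^{-1}\fg\cap W_{-2}$, so $M\in\fg^{-1,-1}$. Let $Y$ and $Y'=[M^+,M]$ be the gradings of the two split pairs. Since $[Y,M]=-2M$,
\[
  \tr(YY')\ =\ \tr([M,Y]M^+)\ =\ 2\tr(MM^+)\ =\ \tr(Y'^2)\,.
\]
By symmetry this also equals $\tr(Y^2)$, so $\tr(Y-Y')^2=0$. Both gradings are self-adjoint at $o$, so $Y=Y'$. Thus $Y$ preserves the flag $e^{-\bi M}o=e^{\bi(N-M)}F$. This says that $Y-2\bi(N-M)\in F^0\fg$. Hence $N-M\in F^0\fg\cap\fg^{-1,-1}=0$.
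\end{proof}

\begin{lemma}\label{L:fixed}
Let $0\ne v\in F^{-j}\fg$ be real and commute with $A_1,\dots,A_d$. Then $|v|_{p_n}\gtrsim t_1^{-j}$. If $d\ge1$ and $|v|_{p_n}=O(t_1^{-j})$, then $v\in W^1_{-2j}$.
\end{lemma}

\begin{proof}
Decompose $v$ into eigenvectors of $(Y_1,\dots,Y_d)$. Let $v_\ell\ne0$ be the component with lexicographically largest eigenvalue $\ell$. For every $t$, the vector $v$ lies in $F^{-j}\fg$ at the point $\exp(\bi\sum t_aA_a)F$. Let each ratio $t_a/t_{a+1}$ grow faster than any power of the next. Then the line through $\Ad(e_1)v$ tends to the line through $v_\ell$, so $v_\ell\in F_{o_1}^{-j}\fg$.

Each $(W^a,o_1)$ is a mixed Hodge structure, so $\ell_a\ge-2j$ for all $a$ by (A2). Returning to the given sequence, \eqref{E:norm} yields
\[
  |v|_{p_n}\ \gtrsim\ \prod_a(t_a/t_{a+1})^{\ell_a/2}\ \ge\ (t_1/t_2)^{\ell_1/2+j}\,t_1^{-j}\,.
\]
Both assertions follow.
\end{proof}

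\subsection{Small horizontal elements}

\begin{proposition}\label{P:small}
Let $j\ge1$, and let $v_n\in\cL$ satisfy
\[
  |v_n|_{p_n}=O(t_1^{-j})\,,\qquad \dist(v_n,F_{p_n}^{-j}\fg)=O(t_1^{-\infty})\,.
\]
Then, along a subsequence, $v_n=v$ is constant. Moreover $v\in F^{-j}\fg$, and $v$ commutes with $A_1,\dots,A_d$.
\end{proposition}

\begin{proof}
We use induction on $d$. If $d=0$, then $t_1=1$ and $v_n$ is bounded, so the discreteness of $\cL$ suffices. For $d\ge1$ we use a second induction, for all $j$ at once. It is on the least $r$ such that every product of $r$ operators $\ad N_i$, with $i\in I_1$, kills all the $v_n$. The case $r=0$ is trivial.

\smallskip
\emph{Step 1: the brackets are constant.} Let $i\in I_1$. The Hodge norms of $N_i$ and $v_n$ at $p_n$ tend to zero. Move $p_n$ to a base point by an element of $G$. By the Zassenhaus lemma \cite[8.16]{Rag}, $\exp N_i$ and $\exp v_n$ generate a nilpotent group for large $n$. Its Zariski closure is connected, so by Lie--Kolchin it is unipotent.

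Apply the Malcev correspondence \cite[Chapter II]{Rag} to the free nilpotent group of class $\dim V$ on two generators. It gives an integer $c>0$, depending only on $\dim V$, with $c[N_i,v_n]\in\cL$. By \eqref{E:Ni} this sequence satisfies the hypotheses with $j+1$ in place of $j$, and it has smaller $r$.

By induction we may assume that $w=[A_1,v_n]$ is constant, lies in $F^{-j-1}\fg$, and commutes with all the $A_a$. Also $|w|_{p_n}=O(t_1^{-j-1})$.

\smallskip
\emph{Step 2: $w=0$.} Pass to a subsequence along which $t_1^j\Ad(e_1)v_n$ converges. The limit $\hat v$ is real and lies in $F_{o_1}^{-j}\fg$. Since $\Ad(e_1)A_1=t_1^{-1}A_1$,
\[
  [A_1,\hat v]\ =\ \lim\,t_1^{j+1}\Ad(e_1)w\,.
\]
If $w\ne0$, Lemma \ref{L:fixed} shows that this is a nonzero element of $W^1_{-2j-2}$. That contradicts Lemma \ref{L:sl2}(i).

\smallskip
\emph{Step 3: removing the first scale.} The sequence $p_n^-=\exp(-\bi t_1A_1)p_n$ is tame, with $d-1$ scales, and $e_2p_n^-\to o_2$. Since $[A_1,v_n]=0$, the distance from $v_n$ to $F^{-j}\fg$ at $p_n^-$ is still $O(t_1^{-\infty})$. By induction on $d$, it remains to show that $|v_n|_{p_n^-}=O(t_2^{-j})$.

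Otherwise $t_2^j|v_n|_{p_n^-}\to\infty$ along a subsequence. We may assume that $\Ad(e_2)v_n/|v_n|_{p_n^-}$ converges, to a nonzero real vector of $F_{o_2}^{-j}\fg$. As $(W^1,o_2)$ is a mixed Hodge structure, this limit is not in $W^1_{-2j-1}$. Since $e_1=(t_1/t_2)^{Y_1/2}e_2$, we get
\[
  |v_n|_{p_n}\ \gtrsim\ (t_1/t_2)^{-j}\,|v_n|_{p_n^-}\,.
\]
So $t_1^j|v_n|_{p_n}\to\infty$, contrary to the hypothesis.
\end{proof}

\subsection{End of the proof}

Suppose that $y_n$ and $y_n'$ stay within bounded distance of subspaces of dimensions $r$ and $r'$. We use induction on $r+r'$. Put both sequences in normal form. If $d=d'=0$, then $p_n$ and $p_n'$ converge in $D$. The theorem then holds because $\Gamma$ acts properly.

Otherwise we may assume that $t_1\le t_1'$ and $t_1'\to\infty$. For $i\in I_1'$, the sequence $v_n=\Ad_{\gamma_n}N_i'$ satisfies the hypotheses of Proposition \ref{P:small} with $j=1$, by \eqref{E:Ni}. So we may take it to be constant. Its norm at $p_n$ is $O(1/t_1')$, and is $\gtrsim1/t_1$ by Lemma \ref{L:fixed}. Hence $t_1\asymp t_1'$ and $d\ge1$. Rescaling $\theta_1'$, we may assume that $t_1'/t_1\to1$.

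Thus $M=\Ad_{\gamma_n}A_1'$ is constant. It lies in $F^{-1}\fg$ and commutes with all the $A_a$. By Lemma \ref{L:fixed} it lies in $W(A_1)_{-2}$. By symmetry, we may also assume that $\Ad_{\gamma_n}^{-1}A_1$ is constant and lies in $W(A_1')_{-2}$.

The elements $e_1\gamma_ne_1'^{-1}\in G$ send $e_1'p_n'\to o_1'$ to $e_1p_n\to o_1$. So a subsequence converges to some $g$ with $go_1'=o_1$. Put
\[
  \hat M\ =\ \Ad_gA_1'\ =\ \lim\,t_1\Ad(e_1)M\,.
\]
The pairs $(A_1,o_1)$ and $(\hat M,o_1)$ are split. The elements $A_1$ and $\hat M$ commute, and each lies in $W_{-2}$ of the other. By Lemma \ref{L:sl2}(ii), $\hat M=A_1$. This means that $t_1|M-A_1|_{p_n}\to0$, and so $M=A_1$ by Lemma \ref{L:fixed}.

Now let $s_n=\min(t_1,t_1')$. Then
\[
  \exp(-\bi s_nA_1)\,p_n\ =\ \gamma_n\exp(-\bi s_nA_1')\,p_n'\,.
\]
The two sides come from the tame sequences with coordinates $y_n-s_n\theta_1$ and $y_n'-s_n\theta_1'$. Along a subsequence one of them has lost its first scale, so $r+r'$ has dropped. By induction $\gamma_n$ is constant along a subsequence, and we obtain vectors $a_n$, $a_n'$ for the new sequences. Adding $s_n\theta_1$ and $s_n\theta_1'$ to them proves the theorem. \qed

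\section{Appendix: asymptotic Hodge theory}\label{S:app}

The following facts hold for real variations. Weight filtrations on $\fg$ and its tensor powers are centered at $0$.

\smallskip\noindent
\textbf{(A1) The Schwarz lemma} \cite[\S3]{Sch}. Horizontal holomorphic maps from the upper half-plane to $D$ are uniformly Lipschitz for the Poincar\'e and Hodge metrics. Consequently, let $N\in F^{-1}\fg$ be real and nilpotent, with $\exp(\bi sN)F\in D$ for all $s>-y$. Then $\exp(yN)$ moves $F$ a bounded distance, and so $|N|_F\le C/y$.

\smallskip\noindent
\textbf{(A2) Weight filtrations} \cite{CK}, \cite[\S\S2--3]{CKS}. Let $F$ lie in a nilpotent orbit for $\s$. Then $W(\s)=W(N)$ is independent of $N\in\s^\circ$, and $\s\subset W(\s)_{-2}\fg$. The pair $(W(\s),F)$ is a mixed Hodge structure polarized by each $N\in\s^\circ$. For a face $\tau$, the filtration $W(\s)$ is the weight filtration of $N$ relative to $W(\tau)$.

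There is an $\bR$--split $\hat F$ with the same graded pieces and with $\s\subset\fg^{-1,-1}$. If a real $N\in\fg^{-1,-1}$ polarizes it, then $\exp(\bi N)\hat F\in D$. The grading $Y$ of $\hat F$ is self-adjoint at that point, and belongs to an $\mathfrak{sl}_2$--triple $(N,Y,N^+)$.

In any real mixed Hodge structure, a real vector in $F^{-j}\cap W_{-2j-1}$ is zero.

\smallskip\noindent
\textbf{(A3) The $\mathrm{SL}_2$--orbit theorem} \cite[4.20]{CKS}, \cite[\S6.1]{KU}. Let $F$ be a positive point of a nilpotent orbit for $A_1,\dots,A_d$. Put $W^a=W(A_1+\dots+A_a)$ and $o_{d+1}=F$. By descending induction on $a$, the pair $(W^a,o_{a+1})$ is a mixed Hodge structure. Let $\hat F_a$ be its $\mathfrak{sl}_2$--splitting, let $Y_a$ be the associated grading, and put $o_a=\exp(\bi A_a)\hat F_a\in D$.

The $Y_a$ commute, and $[Y_a,A_1]=-2A_1$. The structure $(W^1,\hat F_1)$ is polarized by $A_1$, and each $(W^a,o_1)$ is a mixed Hodge structure. With $t_{d+1}=1$ and $e_b=\prod_{a\ge b}(t_a/t_{a+1})^{Y_a/2}\in G$,
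\[
  e_b\exp\Big(\bi\sum_{a\ge b}t_aA_a\Big)F\ \to\ o_b
  \qquad\hbox{as all } t_a/t_{a+1}\to\infty\,.
\]

\smallskip\noindent
\textbf{(A4) Nilpotent orbits and fixed parts} \cite[4.12, 7.22]{Sch}, \cite[\S1]{CKS}, \cite[\S1]{Del}. On a polydisc with boundary coordinates $q_i=e^{2\pi\bi z_i}$, the period map lifts to $\exp(\sum z_iN_i)\psi$, with $\psi$ holomorphic on the polydisc. Along $q_i=0$ we have $N_i\in\psi^{-1}\fg$. Along a boundary stratum, the flags $\exp(\sum_{i\notin J}z_iN_i)\psi$ vary horizontally and generate nilpotent orbits. Their graded pieces form polarized variations, unipotent at infinity.

A polarized real variation on a quasi-projective manifold has semisimple monodromy. Its global flat sections form a constant Hodge substructure.

\smallskip\noindent
\textbf{(A5) The Griffiths bundle} \cite[\S5]{CKS}, \cite[\S5]{Ko1}, \cite[\S6]{BBT}, \cite[\S1]{GGLR}. Take a projective normal crossing completion with unipotent local monodromy. The Chern class of the canonical extension of $\Lambda$ is represented, as a current, by its Chern form. That form is a fixed positive multiple of the squared norm of the Higgs field. The extension is nef, and it is big if the period map is generically immersive. It commutes with pullback. Its restriction to a closed boundary stratum is the extended Griffiths bundle of the graded variation.

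\end{document}
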